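\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}{PROPOSITION}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{corollary}{COROLLARY}[section]
\newtheorem{remark}{REMARK}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Wt}{\widetilde W}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\LARGE\bf Negative Isotropic Eddy Viscosity in Three Dimensions via Bloch Waves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We ask which tensors occur as the eddy viscosity of a steady periodic Navier--Stokes flow in three dimensions, the flow being stable under perturbations of its own period. We prove that these tensors fill an open dense set and include every nonzero isotropic tensor. In particular, negative isotropic eddy viscosity exists in three dimensions, and it occurs at arbitrarily small Reynolds number. The tensor is read from the bottom of the Bloch spectrum, which is regular only along rays because of incompressibility. The main difficulty is to destabilize all long waves while keeping the period cell stable. We resolve it by bringing the cell close to a resonance.
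\end{abstract}

\section{Introduction and Main Result}

We consider a viscous incompressible fluid in $\R^3$, stirred by a steady periodic force:
\begin{equation}\label{NS}
\partial_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+f(y),\qquad \nabla\cdot u=0 .
\end{equation}
Every smooth periodic divergence-free field $U$ is a steady solution, for the force $f=-\nu\Delta U+U\cdot\nabla U$. Small perturbations of $U$ obey
\begin{equation}\label{lin}
\partial_t v-\nu\Delta v+\nabla\cdot(B_Uv)+\nabla\pi=0,\qquad\nabla\cdot v=0,\qquad B_Uz=U\otimes z+z\otimes U .
\end{equation}
Perturbations much longer than the period feel an effective viscosity, called the eddy viscosity. We follow the setting of Dubrulle and Frisch \cite{DF}. A flow $U$ is called \emph{admissible} if
\begin{itemize}
\item it is a real, divergence-free trigonometric polynomial, periodic with respect to some lattice, with $U(-y)=-U(y)$;
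\item it is stable on its cell: the solutions of \eqref{lin} with the same periods and zero mean decay exponentially.
\end{itemize}
We measure its size by the scale-invariant Reynolds number $\mathrm{Rey}(U)=\nu^{-1}\sum_k|U_k|/|k|$, where the $U_k$ are the Fourier coefficients.

Let $\av{\cdot}$ denote the mean over the cell, and put $D(\eta)=\nabla+i\eta$. For small $\eta$ and $z\in\C^3$, let $(\chi,\pi)$ be the periodic solution with zero mean of the cell problem
\begin{equation}\label{cell}
-\nu D(\eta)^2\chi+D(\eta)\cdot\big(B_U(z+\chi)\big)+D(\eta)\pi=\text{constant},\qquad D(\eta)\cdot\chi=0 .
\end{equation}
With the mean stress $\Sigma(\eta)z=\av{B_U(z+\chi)}$, the \emph{eddy viscosity tensor} is
\begin{equation}\label{Astar}
A^*(\eta)z=\nu|\eta|^2z+i\Big(\frac{d}{d\delta}\Big|_{\delta=0}\Sigma(\delta\eta)z\Big)\eta .
\end{equation}
It includes the molecular part. The formal homogenized form of \eqref{lin} is $\partial_tv+A^*(-i\nabla)v+\nabla\pi=0$, $\nabla\cdot v=0$.

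By a \emph{tensor} we mean a real $3\times3$ matrix $A(\eta)$ whose entries are quadratic forms in $\eta$. For a unit vector $e$, let $A[e]$ be the endomorphism of $e^\perp$ obtained by restricting $A(e)$ and projecting back onto $e^\perp$. Only the maps $A[e]$ enter the homogenized system. We therefore identify two tensors when these maps agree for all $e$, and we call the quotient space $\mathcal A$. The \emph{isotropic} tensors are $\nu^*|\eta|^2I$, with $\nu^*\in\R$.

\begin{theorem}\label{main}
Let $\nu>0$ and $\varepsilon>0$. Let $\mathcal E\subset\mathcal A$ be the set of eddy viscosity tensors of admissible flows with $\mathrm{Rey}(U)<\varepsilon$.
\begin{enumerate}
\item[(i)] $\mathcal E$ contains every tensor $A$ which is invariant under the reflection in some plane $e^\perp$ and satisfies $\det A[e]>0$. In particular, it contains $\nu^*|\eta|^2I$ for every real $\nu^*\neq0$.
\item[(ii)] $\mathcal E$ contains an open dense subset of $\mathcal A$.
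\end{enumerate}
\end{theorem}

Combined with Proposition \ref{prop-rel} below, this gives the following.

\begin{corollary}\label{cor}
For every $\nu^*<0$ there is a steady periodic flow, stable on its cell and of arbitrarily small Reynolds number, for which all long waves grow. For every small $\eta\ne0$, the two Bloch modes of \eqref{lin} of momentum $\eta$ near the origin of the spectrum have exponent $|\nu^*||\eta|^2+O(|\eta|^4)$, uniformly in the direction of $\eta$.
\end{corollary}

Negative viscosity has long been proposed as a mechanism by which small eddies feed large ones; see Kraichnan \cite{Kr1} and Sivashinsky and Yakhot \cite{SY}. The classical example is the Kolmogorov flow \cite{MS}. The long-wave instability of general periodic shear flows in the plane was proved recently by Colombo, Dolce, Montalto and Ventura \cite{CDMV}. In these examples the viscosity is negative only in some directions. In two dimensions, hexagonal symmetry forces isotropy, and Gama, Vergassola and Frisch \cite{GVF} found numerically a steady flow with negative isotropic eddy viscosity. In three dimensions even cubic symmetry does not force isotropy. The closest work is that of Wirth, Gama and Frisch \cite{WGF}, who showed numerically that a flow with cubic symmetry can have a negative eddy viscosity in certain directions; see also \cite{Al} for thin layers. To our knowledge, the existence of a three-dimensional flow with negative isotropic eddy viscosity had remained open. The rigorous derivations of eddy viscosity from small-scale noise \cite{FL,DP,Ag} concern modified equations and yield additional dissipation.

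The first goal of this paper is to settle this existence question. The second is to determine the closure of the set of all eddy viscosities. By Theorem \ref{main}(ii) it is the whole space, so no nontrivial closed constraint (a sign, a symmetry, a bound in terms of $\mathrm{Rey}(U)$) holds in general. This is an analogue for fluids of the realizability theorems for elastic composites \cite{MC,CS}, in which positivity does survive.

Our starting point is the Bloch wave analysis of the Stokes system by Allaire, Ghosh and Vanninathan \cite{AGV}, which continues \cite{ACFO}. There the incompressibility of the mean mode is imposed by a Lagrange multiplier along each ray $\eta=\delta e$. This leads to a \emph{propagation relation} on $e^\perp$, which determines the homogenized operator but not the full tensor. We use the relation in the opposite sense: we prescribe the maps $A[e]$ and construct the microstructure.

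The construction has two scales. At the fine scale, weak triads of waves produce a stress proportional to the local mean velocity. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. At the coarse scale, we let this stress oscillate in one direction with zero mean. The idea that fluctuations of an alpha effect can produce negative diffusion is due to Kraichnan \cite{Kr2}, for magnetic fields.

\begin{remark}\rm
The theorem concerns the linearized equation, and the force is designed for the purpose. The period cell of our flows is long and thin. We do not know whether $\mathcal E=\mathcal A$; in particular, the zero tensor is obtained only as a limit. The proof needs two transverse directions and does not apply in the plane.
\end{remark}

The paper is organized as follows. Section \ref{s2} derives the propagation relation for a class of media which contains \eqref{lin}. Section \ref{s3} computes the homogenized tensor of a layered medium. Section \ref{s4} builds stable layered media with a prescribed tensor. In Section \ref{s5} we approximate these media by true flows and prove Theorem \ref{main}. Replacing $U$ by $U/\nu$ and rescaling time, we assume from now on that $\nu=1$.

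\section{Bloch waves}\label{s2}

A \emph{medium} is a smooth, real, odd field $B(y)$ of linear maps from $\R^3$ to the symmetric matrices, whose Fourier frequencies lie in a discrete subgroup $\Lambda$ of $\R^3$. We allow $\Lambda$ to have rank one. All fields below have frequencies in $\Lambda$. The field $B_U$ is an example of a medium. The Bloch eigenvalue problem is
\begin{equation}\label{bloch}
-D(\eta)^2\phi+D(\eta)\cdot(B\phi)+D(\eta)\pi=\lambda\phi,\qquad D(\eta)\cdot\phi=0 .
\end{equation}
The medium is \emph{stable} if, for $\eta=0$ and $\av\phi=0$, there is no eigenvalue with $\re\lambda\le0$. The operator is sectorial with compact resolvent, so for $B_U$ this is stability on the cell.

We use the spaces $\ell_r$ with norms $\|v\|_r=\sum_k(1+|k|)^r|v_k|$. Put $P_\xi=I-\xi\otimes\xi/(\xi\cdot\xi)$. Let $G(\lambda,\eta)$ be the multiplier, acting on matrix fields, given by
\[
(G\sigma)_0=0,\qquad (G\sigma)_k=-i\,(\xi\cdot\xi-\lambda)^{-1}P_\xi\,\sigma_k\,\xi\quad(k\ne0,\ \xi=k+\eta).
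\]
It is analytic for small complex $(\lambda,\eta)$. For $\re\lambda\le0$, the operator $G(\lambda,0)$ is bounded from $\ell_r$ to $\ell_{r+1}$ uniformly in $\lambda$, and its norm on $\ell_r$ is at most $C(1+|\lambda|)^{-1/2}$.

The nonzero modes of \eqref{bloch} read $\phi=\av\phi+GB\phi$. By the Fredholm alternative, $B$ is stable if and only if $I-G(\lambda,0)B$ is invertible for all $\re\lambda\le0$. In that case we define, for small $(\lambda,\eta)$,
\begin{equation}\label{Sig}
\Sigma(\lambda,\eta)z=\big\langle B\,(I-G(\lambda,\eta)B)^{-1}z\big\rangle ,
\end{equation}
and we define $A^*=A^*(B)$ by \eqref{Astar} with $\lambda=0$. We record three facts.
\begin{itemize}
\item For fixed $\Lambda$, stability is an open condition and $A^*(B)$ is continuous, both with respect to $\|B\|_0$.
\item Adding a scalar multiple of $I$ to the matrix $Bv$ changes only the pressure. It affects neither stability nor the class of $A^*$ in $\mathcal A$.
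\item Since $B$ is odd, the change $y\to-y$ gives $\Sigma(\lambda,-\eta)=-\Sigma(\lambda,\eta)$. Complex conjugation then shows that $A^*$ is real.
\end{itemize}

\begin{proposition}\label{prop-rel}
Let $B$ be stable. There is $r>0$ with the following property. As $\delta\to0^+$, the eigenvalues of \eqref{bloch} with $\eta=\delta e$ and $|\lambda|<r$, divided by $\delta^2$, converge to the two eigenvalues $\mu$ of the propagation relation
\begin{equation}\label{propag}
A^*(e)z+q_0\,e=\mu z,\qquad e\cdot z=0 .
\end{equation}
The convergence is uniform in the unit vector $e$. If $A^*=\nu^*|\eta|^2I$, then $\lambda=\nu^*\delta^2+O(\delta^4)$.
\end{proposition}

\begin{proof}
Choose $r$ so that $I-GB$ is invertible for $|\lambda|,|\eta|\le r$. Then $\phi$ is determined by $z=\av\phi$, and \eqref{bloch} is equivalent to its mean:
\[
e\cdot z=0,\qquad \delta^2z+i\delta\,\big(\Sigma(\lambda,\delta e)z\big)e+i\delta\av\pi\,e=\lambda z .
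\]
The mean pressure is the Lagrange multiplier of the constraint $e\cdot z=0$. Since $\Sigma$ is odd in $\eta$, projection onto $e^\perp$ gives
\[
\delta^{-2}\lambda\,z=A^*[e]z+O(|\lambda|+\delta^2)z ,
\]
with an error matrix analytic in $\lambda$. Hence $\lambda=O(\delta^2)$ and the error is $O(\delta^2)$. Rouch\'e's theorem applied to the determinant finishes the proof.
\end{proof}

\begin{remark}\rm
In the self-adjoint case, \eqref{propag} is the relation of \cite{AGV}, obtained there by differentiating Rellich branches. Such branches need not exist here, so we have kept the whole $2\times2$ block.
\end{remark}

\section{Computation of derivatives}\label{s3}

A medium is \emph{layered} if it depends only on $s=y_1$, with $\Lambda=\Z e_1$. We write $v=(v_1,v_\perp)$, and a prime denotes $d/ds$. We consider media of the form
\begin{equation}\label{layer}
Bv=\begin{pmatrix}0&t^T\\ t&\tau\end{pmatrix},\qquad t=Mv_\perp+v_1h,\qquad \tau=T(v_\perp)+v_1S ,
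\end{equation}
where $M=\Phi'\Phi^{-1}$ and $h=g'-Mg$. The four data are smooth and $2\pi$-periodic:
\begin{itemize}
\item $\Phi$ is even, with values in the invertible $2\times2$ matrices;
\item $g$ is even and $\R^2$-valued, with zero mean;
\item $S$ is odd, with values in the space $\mathrm{Sym}_2$ of symmetric $2\times2$ matrices;
\item $T$ is odd, with values in the linear maps $\R^2\to\mathrm{Sym}_2$.
\end{itemize}

A divergence-free field $v(s)$ with zero mean has $v_1=0$. So the cell operator is
\begin{equation}\label{1d}
v_\perp\mapsto-v_\perp''+(Mv_\perp)' ,
\end{equation}
and stability depends on $\Phi$ alone. Let $\Phi$ be stable. Then $\av\Phi$ and $\av{\Phi^{-1}}$ are invertible: if one of them annihilated a vector $c\neq0$, then $\Phi c$ or $\Phi\int_0^s\Phi^{-1}c$ would be a null vector of \eqref{1d} with zero mean. Put
\[
W=\Phi\av\Phi^{-1},\qquad \Wt=\av{\Phi^{-1}}^{-1}\Phi^{-1},\qquad K(\Phi)=\Wt W=\big(\av\Phi\av{\Phi^{-1}}\big)^{-1}.
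\]
Let $Z$ and $\Omega$ be the odd periodic matrix functions defined by
\[
Z'=\Wt-I,\qquad \Omega'z=(W-I)z_\perp+z_1g .
\]
Finally, let $\varrho=\mathrm{diag}(1,-1,-1)$. Since $-I$ acts trivially on tensors, invariance under $\varrho$ is the same as invariance under the reflection in $e_1^\perp$.

We first choose coordinates for tensors.

\begin{lemma}\label{coord}
Every element of $\mathcal A$ has a representative which, for $\eta\cdot z=0$, takes the form
\begin{equation}\label{rep}
\begin{gathered}
A(\eta)z=|\eta|^2z-\begin{pmatrix}0&\hat t^{\,T}\\ \hat t&\hat\tau\end{pmatrix}\eta,\\
\hat t=\eta_1(I-K)z_\perp+\ba(z_\perp)\eta_\perp+z_1\bc\,\eta_\perp,\qquad
\hat\tau=\eta_1\bb(z_\perp)+\bd(\eta_\perp,z).
\end{gathered}
\end{equation}
Here $K=A[e_1]$ and $\bc$ are $2\times2$ matrices, the maps $\ba:\R^2\to\R^{2\times2}$ and $\bb:\R^2\to\mathrm{Sym}_2$ are linear, and $\bd:\R^2\times\R^3\to\mathrm{Sym}_2$ is bilinear. The representative can be chosen to depend affinely on $A$. Moreover:
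\begin{enumerate}
\item[(i)] If $A$ is $\varrho$-invariant, we can take $\ba=0$, $\bb=0$ and $\bd(\cdot,e_1)=0$.
\item[(ii)] If $K$ is invertible, then $e_1$ is a critical point of $e\mapsto\det A[e]$ if and only if
\begin{equation}\label{trace}
\tr\big[x\mapsto K^{-1}(\ba(x)+\bb(x))\eta_\perp\big]=0\quad\text{for all }\eta_\perp .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $z$, write the $i$-th component of $|\eta|^2z-A(\eta)z$ as $C_{ijk}\eta_j\eta_k$, with $C$ symmetric in $j,k$. This vector equals $\sigma\eta$ for the symmetric matrix $\sigma_{ij}=(C_{ijk}+C_{jik}-C_{kij})\eta_k$. Subtract $\sigma_{11}I$ from $\sigma$, and replace $\eta_1z_1$ by $-\eta_\perp\cdot z_\perp$. This gives \eqref{rep}. Averaging over $\{I,\varrho\}$ gives (i).

For (ii), take $\eta=(1,\eta_\perp)$ and parametrize $\eta^\perp$ by $x\mapsto(-\eta_\perp\cdot x,x)$. This map is an isometry up to $O(|\eta_\perp|^2)$. In these coordinates, $A[\eta/|\eta|]$ is
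\[
x\mapsto Kx-(\ba(x)+\bb(x))\eta_\perp+O(|\eta_\perp|^2)x .
\]
It remains to differentiate the determinant.
\end{proof}

\begin{proposition}\label{formula}
If $\Phi$ is stable, the tensor $A^*$ of the medium \eqref{layer} is given by \eqref{rep} with $K=K(\Phi)$ and
\begin{align*}
\ba(x)&=\big\langle \Wt g\otimes Wx-Z\,T(Wx)\big\rangle, &
\bb(x)&=\big\langle T(WK^{-1}ZKx)\big\rangle,\\
\bc&=\big\langle \Wt g\otimes g-Z\,T(g)-ZS\big\rangle, &
\bd(\eta_\perp,z)&=-\big\langle(\eta_\perp\cdot\Omega z)\,S\big\rangle+\bd_0(\eta_\perp,z).
\end{align*}
The term $\bd_0$ is affine in $S$, polynomial in $T$, and zero when $T=0$.
\end{proposition}

\begin{proof}
Expand the solution of \eqref{cell} as $z+\chi=v^0+iv^1+O(|\eta|^2)$, with $v^1$ linear in $\eta$. By parity, $v^0$ is even and $v^1$ is odd. Let $(t^j,\tau^j)$ be the blocks of $Bv^j$. By \eqref{Astar}, $\hat t=\av{t^1}$ and $\hat\tau=\av{\tau^1}$.

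\paragraph{Zeroth order:}
We have $v^0=(z_1,w)$, and the pressure vanishes at this order. The function $-w'+t^0$ is constant and odd, hence zero. Since $\av w=z_\perp$,
\[
w=Wz_\perp+z_1g,\qquad t^0=w',\qquad \tau^0=T(w)+z_1S .
\]

\paragraph{First order:}
Write $v^1=(\omega,u)$. The divergence condition gives $\omega'=-\eta_\perp\cdot(w-z_\perp)$, so $\omega=-\eta_\perp\cdot\Omega z$. Using $t^0=w'$, the transverse equation becomes
\begin{equation}\label{first}
(-u'+t^1)'=\eta_1w'-\tau^0\eta_\perp,\qquad t^1=Mu+\omega h .
\end{equation}
Multiply \eqref{first} on the left by $Z$ and take the mean. Since $\Wt'=-\Wt M$ and $\Wt h=(\Wt g)'$, integration by parts gives
\[
\hat t=\big\langle\Wt g\;\eta_\perp\cdot(w-z_\perp)\big\rangle-\eta_1\big\langle(\Wt-I)w\big\rangle-\av{Z\tau^0}\eta_\perp .
\]
Now $\av{(\Wt-I)w}=(K-I)z_\perp+z_1\av{\Wt g}$. The two terms containing $\av{\Wt g}$ cancel because $\eta\cdot z=0$. This yields $K$, $\ba$ and $\bc$.

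Next, $\hat\tau=\av{T(u)}+\av{\omega S}$. When $\eta_\perp=0$ and $z_1=0$, the odd solution of \eqref{first} is $u=\eta_1WK^{-1}ZKz_\perp$. Indeed $WK^{-1}\Wt=I$, so this function satisfies $-u'+Mu=\eta_1(W-K)z_\perp$. This yields $\bb$. The rest of $\av{T(u)}$ is $\bd_0$. It has the stated form because $u$ is affine in $(T,S)$.
\end{proof}

\section{Recovery of a layered medium from its tensor}\label{s4}

For positive scalar $\Phi$, the formula for $K(\Phi)$ is the classical one for diffusion in a periodic potential, and $K$ is positive. We show that matrix-valued $\Phi$ can reverse the sign without loss of stability.

\begin{proposition}\label{axial}
Let $K$ be a real $2\times2$ matrix with $\det K>0$. There is a stable $\Phi$ with $K(\Phi)=K$ such that
\begin{enumerate}
\item[(i)] the map $\Phi\mapsto K(\Phi)$ has a surjective differential at $\Phi$;
\item[(ii)] the constant $1$ and the eight entries of $\Phi$ and $\Phi^{-1}$ are linearly independent functions.
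\end{enumerate}
\end{proposition}

\begin{proof}
We identify $\R^2$ with $\C$. Every real matrix is then $p+\tilde p\,\mathsf C$, where $p,\tilde p\in\C$ and $\mathsf C$ is complex conjugation. Its trace is $2\re p$ and its determinant is $|p|^2-|\tilde p|^2$. The spectral parameter $\lambda$ acts on the complexification of $\R^2$. We write $J_0$ and $I_0$ for the Bessel functions.

\medskip\noindent{\bf Step 1. Characteristic functions.}
For a pair $(\rho,r)$ of bounded, even, periodic matrix functions, consider the system
\begin{equation}\label{string}
w'=rj,\qquad j'=-\lambda\rho w .
\end{equation}
Let $E(\lambda)=\pi^{-1}\int_0^\pi\rho w$ for the matrix solution with $w(0)=I$, $j(0)=0$. Let $F(\lambda)=\pi^{-1}w(\pi)$ for the matrix solution with $w(0)=0$, $j(0)=I$. These functions are entire, with $E(0)=\av\rho$ and $F(0)=\av r$. By the Picard series, they are continuous, locally uniformly in $\lambda$, under bounded weak convergence of $(\rho,r)$.

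For the pair $(\Phi,\Phi^{-1})$, put $v_\perp=\Phi w$. The zeros of $\det E$ and $\det F$ are then exactly the eigenvalues of \eqref{1d} on even and on odd functions with zero mean. We call a general pair stable if $\det E\det F$ has no zero with $\re\lambda\le0$.

We shall need a bound on such zeros for pairs $(a\Phi,\Phi^{-1}b)$, where $a,b$ are complex functions, bounded above and below in modulus, with arguments in $[-\pi/8,\pi/8]$. A zero $\lambda\ne0$ gives a periodic solution of \eqref{string}, and $v=\Phi w\neq0$ satisfies
\[
\int \overline{v'}\cdot b^{-1}v'-\lambda\int\bar v\cdot av=\int\overline{v'}\cdot b^{-1}Mv .
\]
If $\re\lambda\le0$, the two terms on the left make an angle of at most $3\pi/4$. Hence $\|v'\|^2+|\lambda|\|v\|^2\le C\|v'\|\|v\|$ in $L^2$, and
\begin{equation}\label{apriori}
|\lambda|\le C .
\end{equation}
The constant depends only on $\sup|M|$ and on the bounds for $|a|$ and $|b|$.

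\medskip\noindent{\bf Step 2. A resonant medium.}
Take $\Phi=e^{i\zeta\cos s}$ with $\zeta$ real, so that $\av{\Phi^{\pm1}}=J_0(\zeta)$. On complex scalar functions with zero mean, \eqref{1d} preserves the positive frequencies and the negative frequencies. The map $s\to-s$ exchanges the two blocks. In the variables $x_k=v_k/\sqrt k$, $k\ge1$, the first block is
\[
x\mapsto k^2x_k-\tfrac{i\zeta}{2}\Big(\sqrt{k(k-1)}\,x_{k-1}-\sqrt{k(k+1)}\,x_{k+1}\Big).
\]
This is a self-adjoint tridiagonal operator with compact resolvent. Its lowest eigenvalue $\mu(\zeta)$ is simple and concave in $\zeta$, and $\mu(0)=1$.

By Step 1, zero is an eigenvalue if and only if $J_0(\zeta)=0$. Let $\zeta_0$ be the first positive zero of $J_0$. Then $\mu(\zeta_0)=0$, and concavity gives $\mu'(\zeta_0)<0$. Each eigenvalue has an even and an odd eigenfunction, so the scalar functions $E$ and $F$ both vanish at $\lambda=\mu(\zeta)$. Differentiating this identity in $\zeta$, we find for $\Phi_0=e^{i\zeta_0\cos s}$ that
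\[
E(0)=F(0)=0,\qquad \partial_\lambda E(0)=\partial_\lambda F(0)=-R,\qquad R=J_0'(\zeta_0)/\mu'(\zeta_0)>0 .
\]
All other zeros of $E$ and $F$ are real and positive.

Now let $\alpha\in\C\setminus\{0\}$ with $|\arg\alpha|<\pi/8$. The pair $(\alpha\Phi_0,\Phi_0^{-1}\alpha)$ has scalar characteristic functions $\alpha E(\alpha^2\lambda)$ and $\alpha F(\alpha^2\lambda)$. Viewed as a real system, it has these together with their conjugates. So each of its two determinants has a double zero at the origin and no other zero with $\re\lambda\le0$.

\medskip\noindent{\bf Step 3. A factorization of $K^{-1}$.}
Write $K^{-1}=p+\tilde p\,\mathsf C$, so that $|p|>|\tilde p|$. Put $\alpha=I_0(\gamma)$, where $\gamma=0$ or $\gamma=(1+i)/4$. The second choice has $0<\arg\alpha<\pi/8$. For at least one of the two choices, $\alpha^{-6}p$ is therefore not a negative real number. Fix such a choice, and let $\beta$ be the square root of $\alpha^{-6}p$ with $\re\beta>0$.

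Put $\tilde x=L\alpha^2\beta$, with $L>0$ large. We solve for $x,q\in\C$ the equation
\begin{equation}\label{fact}
\alpha\,(x+q\mathsf C)(\tilde x-q\mathsf C)\,\alpha=K^{-1},
\end{equation}
that is, $\alpha^2(x\tilde x-|q|^2)=p$ and $|\alpha|^2q(\bar{\tilde x}-x)=\tilde p$. The implicit function theorem in the unknowns $(Lx,Lq)$ gives a nondegenerate solution
\[
x=\alpha^2\beta/L+O(L^{-3}),\qquad q=|\alpha|^{-2}\tilde p/\bar{\tilde x}+O(L^{-3}).
\]
For large $L$ we have $|q|<|x|$ and $|q|<|\tilde x|$. The matrices
\begin{equation}\label{two}
\alpha^{-2}(x+q\mathsf C)\qquad\text{and}\qquad\alpha^{-2}(\tilde x-q\mathsf C)
\end{equation}
then have positive trace and positive determinant, so their eigenvalues have positive real part. We fix such an $L$.

\medskip\noindent{\bf Step 4. Leaving the resonance.}
The functions $1$ and $\Phi_0^{-2}$ are linearly independent. Choose a smooth even complex function $\psi$, depending affinely on $x$, with $\av\psi=x$ and $\av{\psi\Phi_0^{-2}}=-\tilde x$. Put $\Phi_\epsilon=\Phi_0+\epsilon(\psi+q\mathsf C)$. Since $\Phi_0^{-1}\mathsf C\Phi_0^{-1}=\mathsf C$,
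\[
\av{\Phi_\epsilon}=\epsilon(x+q\mathsf C),\qquad\av{\Phi_\epsilon^{-1}}=\epsilon(\tilde x-q\mathsf C)+O(\epsilon^2).
\]
For the pair $(\rho,r)=(\alpha\Phi_\epsilon,\Phi_\epsilon^{-1}\alpha)$ and bounded $\mu$, Step 2 gives
\[
E(\epsilon\mu)=\epsilon\alpha\,(x+q\mathsf C-R\alpha^2\mu)+O(\epsilon^2),\qquad
F(\epsilon\mu)=\epsilon\,(\tilde x-q\mathsf C-R\alpha^2\mu)\,\alpha+O(\epsilon^2).
\]
By Rouch\'e's theorem, the four zeros near the origin are $\epsilon/R$ times the eigenvalues of the matrices \eqref{two}, up to $o(\epsilon)$. By \eqref{apriori} and continuity, there is no other zero with $\re\lambda\le0$. So the pair is stable for small $\epsilon>0$.

Moreover, $\epsilon^{-2}\av\rho\av r$ converges to the left side of \eqref{fact}, in $C^1$ as a function of $(x,q)$. After changing $(x,q)$ by $o(1)$, it equals $K^{-1}$ and has an invertible differential. Fix such an $\epsilon\in(0,1)$. Dividing both $\rho$ and $r$ by $\epsilon$ multiplies all the zeros by $\epsilon^2$. Thus the pair
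\begin{equation}\label{pair}
\big(\epsilon^{-1}\alpha\,\Phi_\epsilon,\ \Phi_\epsilon^{-1}\,\epsilon^{-1}\alpha\big)
\end{equation}
is stable, and the product of its two means is $K^{-1}$.

\medskip\noindent{\bf Step 5. Return to pairs of the form $(\Phi,\Phi^{-1})$.}
Choose $\kappa>0$ with $I_0(\kappa)=1/\epsilon$, and put
\[
\psi_n=\gamma\cos ns+\kappa\cos n^2s,\qquad \Phi=e^{\psi_n}\Phi_\epsilon .
\]
As $n\to\infty$, both $e^{\psi_n}$ and $e^{-\psi_n}$ converge weakly to $I_0(\gamma)I_0(\kappa)=\alpha/\epsilon$. So $(\Phi,\Phi^{-1})$ converges weakly to \eqref{pair}, and the product of the means converges in $C^1$ as a function of $(x,q)$. A further change of $(x,q)$ by $o(1)$ gives $K(\Phi)=K$ and (i). Since $|\mathrm{Im}\,\psi_n|<\pi/8$, the bound \eqref{apriori} holds uniformly in $n$, with $\Phi_\epsilon$ in the role of $\Phi$. By continuity of $E$ and $F$, the function $\Phi$ is stable for large $n$.

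\medskip\noindent{\bf Step 6. Independence.}
The differential in (i) is given by integration against a bounded kernel. So it remains surjective on even variations which vanish on $I\cup(-I)$, if $I\subset(0,\pi)$ is a short interval.

The nine functions $1$, $H_{ij}$, $(H^{-1})_{ij}$ of an invertible matrix $H$ are rational and linearly independent. Hence their $9\times9$ evaluation matrix is invertible for a dense set of choices of nine matrices. An arbitrarily small smooth even change of $\Phi$, supported in $I\cup(-I)$, therefore gives (ii) on $I$. We then restore the value $K$ by a small variation vanishing on $I\cup(-I)$. Stability and (i) are open conditions, so they persist.
\end{proof}

We now prescribe the remaining coefficients. Continuity of a family of media is understood in the $C^\infty$ topology.

\begin{proposition}\label{family}
\begin{enumerate}
\item[(i)] Let $A_0$ be $\varrho$-invariant with $\det A_0[e_1]>0$. For $\varrho$-invariant $A$ near $A_0$, there is a continuous family of stable, $\varrho$-invariant layered media $B_A$ with $A^*(B_A)=A$.
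\item[(ii)] There is a dense set of $A_0\in\mathcal A$ with the following property. For all $A$ near $A_0$, there are continuous families of rotations $Q_A$ and of stable layered media $B_A$, such that $A$ is the image of $A^*(B_A)$ under $Q_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $g=0$ and $T=0$, so that the medium is $\varrho$-invariant. By Proposition \ref{axial} and the implicit function theorem, there is a continuous family of stable $\Phi_A$ with $K(\Phi_A)=A[e_1]$, all satisfying Proposition \ref{axial}(ii). The four entries of $Z$ and the four entries of the last two columns of $\Omega$ are linearly independent odd functions, because their derivatives are independent. So the eight moments of $S$ against them can be prescribed freely in $\mathrm{Sym}_2$, continuously in $A$. By Proposition \ref{formula} we obtain arbitrary $\bc$ and arbitrary $\bd(\eta_\perp,z_\perp)$, while $\ba$, $\bb$ and $\bd(\cdot,e_1)$ vanish. Lemma \ref{coord}(i) concludes the proof.

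\medskip
(ii) We start from any tensor $A_0$ and change it several times by arbitrarily small amounts.

\medskip\noindent{\bf Step 1. Choice of the axis.}
The symmetric trace-free part of $A_0[e]$ vanishes for some $e$. Otherwise its positive eigenline would be a continuous line field on the sphere. (This is the usual argument for the existence of acoustic axes in crystals.) At such an $e$, the map $A_0[e]$ is multiplication by a complex number. After adding a small isotropic tensor, $\det A_0[e]>0$.

Rotate so that $e_1$ maximizes $\det A_0[\cdot]$, and put $K=A_0[e_1]$. Subtract from $A_0$ the tensor $z\mapsto\delta|\eta_\perp|^2(0,Kz_\perp)$, with $\delta>0$ small. This multiplies $\det A_0[e]$ by $1-2\delta|e_\perp|^2+O(|e_\perp|^3)$. So $e_1$ becomes a nondegenerate critical point, and \eqref{trace} holds. Take $\Phi$ from Proposition \ref{axial}. Choose $g$ so that its two components and the nine functions of that proposition are linearly independent.

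\medskip\noindent{\bf Step 2. The map $T\mapsto(\ba,\bb)$ is onto the subspace \eqref{trace}.}
The term of $\ba$ containing $g$ satisfies \eqref{trace}, since its trace is
\[
\eta_\perp\cdot\av{WK^{-1}\Wt g}=\eta_\perp\cdot\av g=0 .
\]
The entries of $Z$ are independent, so the moments of $T\circ W$ against them are arbitrary. The range of the linear part of the map is therefore spanned by the pairs
\[
\ba(x)=-(l\cdot x)\,p\otimes\sigma q,\qquad\bb(x)=(l\cdot K^{-1}p)\,(q\cdot Kx)\,\sigma ,
\]
with $l,p,q\in\R^2$ and $\sigma\in\mathrm{Sym}_2$. Each such pair satisfies \eqref{trace}, and their sums give every $\bb$. If $l\cdot K^{-1}p=0$, then $\bb=0$, and $x\mapsto K^{-1}\ba(x)\eta_\perp$ is an arbitrary nilpotent matrix times an arbitrary linear form in $\eta_\perp$. Nilpotent matrices span the trace-free ones, so the claim follows. We restrict $T$ to a finite-dimensional space on which the map is still onto.

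\medskip\noindent{\bf Step 3. The map $S\mapsto(\bc,\bd)$.}
The ten entries of $Z$ and $\Omega$ are independent. So for $T=0$ this affine map is a bijection on a suitable finite-dimensional space of functions $S$. Its determinant is a polynomial in $T$. It is therefore a bijection for a dense open set of $T$.

Change $(\ba,\bb)$ slightly within \eqref{trace}, so that it is attained by such a $T$. The point $e_1$ remains a nondegenerate critical point. Since $S$ does not affect $K$, $\ba$ or $\bb$, the modified $A_0$ is the tensor of a stable layered medium.

\medskip\noindent{\bf Step 4. Nearby tensors.}
For $A$ near $A_0$, the critical point persists and moves continuously. Choose a continuous family of rotations taking it to $e_1$, so that \eqref{trace} holds for the rotated tensor. Then solve successively for $\Phi$, $T$ and $S$. Each of the three maps is a submersion onto its target at the base point, and the subspace \eqref{trace} has constant dimension. So the solutions can be chosen continuously in $A$.
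\end{proof}

\section{Homogenization result}\label{s5}

It remains to replace layered media by media of the form $B_U$.

\begin{proposition}\label{approx}
Let $B_A$ be a continuous family of stable layered media, indexed by a compact set, and let $\varepsilon>0$. There is a continuous family of admissible flows $U_A$, with a common period lattice, such that
\[
\mathrm{Rey}(U_A)<\varepsilon,\qquad|A^*(B_{U_A})-A^*(B_A)|<\varepsilon .
\]
If the $B_A$ are $\varrho$-invariant, the $U_A$ can be taken $\varrho$-invariant.
\end{proposition}

\begin{proof}
By the continuity noted in Section \ref{s2}, we may assume that the $B_A$ are trigonometric polynomials of degree at most $n_0$. All estimates below are uniform in $A$, and we drop this index.

\paragraph{Step 1. The stress of a triad:}
Let $k,l\in\Z^3$ be nonzero and orthogonal. Put
\[
b=k\times l,\qquad\theta=\cos(k\cdot y)\sin(l\cdot y),\qquad V=l\cos(2k\cdot y).
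\]
For a constant $\beta$, the field $u=\theta b+\beta V$ is divergence-free. With $G_0=G(0,0)$, we claim that
\begin{equation}\label{triad}
\av{B_uG_0B_uG_0B_uz}=\beta\,\mathsf S_{k,l}\,z,\qquad
\mathsf S_{k,l}\,z=-\frac{|l|^2}{4\varkappa^2}\,(l\cdot z)\,b\otimes b,\qquad\varkappa=|k|^2+|l|^2 .
\end{equation}
Three frequencies of $u$ can sum to zero only if one comes from $V$ and two come from $\theta$. We have
\[
G_0B_uz=-\varkappa^{-1}(z\cdot\nabla\theta)\,b+\beta\widetilde V,\qquad\widetilde V=-(-\Delta)^{-1}(z\cdot\nabla V).
\]
Since $b\cdot\nabla$ annihilates all these fields, $G_0B_uG_0B_uz$ has no term quadratic in $\theta$. Its term bilinear in $\theta$ and $V$ is
\[
\beta\,(-\Delta)^{-1}\big(\varkappa^{-1}V\cdot\nabla(z\cdot\nabla\theta)-\widetilde V\cdot\nabla\theta\big)\,b .
\]
Now $-\Delta\theta=\varkappa\theta$ and $\av{\theta\,\widetilde V\cdot\nabla\theta}=0$. So the left side of \eqref{triad} equals
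\[
-2\beta\varkappa^{-2}\av{(V\cdot\nabla\theta)(z\cdot\nabla\theta)}\,b\otimes b .
\]
The last mean is $|l|^2(l\cdot z)/8$, which proves \eqref{triad}.

The maps $z\mapsto(l\cdot z)\,b\otimes b$ with $l\perp b$, together with the maps $z\mapsto(p\cdot z)I$, span all linear maps from $\R^3$ to the symmetric matrices. Indeed, a linear functional which vanishes on the first family takes the value $(l\cdot b)(c\cdot b)$ on $(l\cdot z)\,b\otimes b$, for some $c$ and all $l,b$. Its value on $(p\cdot z)I$ is then $p\cdot c$, so it vanishes on the second family only if $c=0$.

\paragraph{Step 2. The flow:}
Rational orthogonal pairs are dense among all orthogonal pairs. So we can choose fifteen integer pairs $(k_a,l_a)$ whose tensors $\mathsf S_a$ form a basis modulo the maps $(p\cdot z)I$. We can also require that the first components of $b_a$, $k_a$ and $k_a\pm l_a$ are nonzero.

Multiply the pairs by rapidly increasing integers. Then any three of the frequencies $\pm2k_a$, $\pm k_a\pm l_a$ which sum to zero have the same index $a$. Modulo multiples of $I$, we write
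\[
B=\sum_a\beta_a(s)\,\mathsf S_a ,
\]
with odd trigonometric polynomials $\beta_a$ depending linearly on $B$. From now on $B$ denotes this sum.

In the $\varrho$-invariant case we add the fifteen pairs $(\varrho k_a,\varrho l_a)$, and give the coefficient $\beta_a/2$ to each pair and to its image. No mixed triad appears. Indeed, the frequencies $\kappa$ of the pair $a$ lie in $b_a^\perp$, while $b_a\cdot\varrho\kappa=2(b_a)_1\kappa_1\ne0$.

For a large integer $N$, with $P$ the Leray projection, put
\begin{equation}\label{flow}
U=N^{2/3}\,P\sum_a\Big(\theta_a(Ny)\,b_a+\beta_a(y_1)\,V_a(Ny)\Big).
\end{equation}
This is a real, odd, divergence-free trigonometric polynomial with frequencies in $\Lambda_N=\Z\times N\Z\times N\Z$. It is $\varrho$-invariant in the invariant case. Its frequencies have the form $N\kappa+ne_1$, with $\kappa$ in a fixed finite subset of $\Z^3\setminus\{0\}$ and $|n|\le n_0$. Its coefficients are
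\[
N^{2/3}\big(u_{\kappa,n}+O(N^{-1})\big),\qquad u_{\kappa,n}\cdot\kappa=0,
\]
with $u_{\kappa,n}$ independent of $N$. Hence $\mathrm{Rey}(U)=O(N^{-1/3})$.

\paragraph{Step 3. Elimination of the high frequencies:}
We work with two sets of parameters: either $\eta=0$ and $\re\lambda\le0$, or $\lambda=0$ and $\eta$ in a small fixed complex ball.

Let $\Pi$ be the projection on the frequencies $me_1$ with $|m|\le N/4$. All other points of $\Lambda_N$ have modulus larger than $N/4$. So on $\ell_0$, the operator $G_h=G(I-\Pi)$ has norm $O(N^{-1})$, while $B_U$ has norm $O(N^{2/3})$.

For a constant $z$, the equation $v=z+GB_Uv$ is therefore equivalent to $v=(I-G_hB_U)^{-1}\Pi v$ together with
\begin{equation}\label{red}
\Pi v=z+G\,\mathcal B_N\,\Pi v,\qquad
\mathcal B_N=\sum_{j\ge0}\mathcal B_N^{(j)},\qquad \mathcal B_N^{(j)}=\Pi B_U(G_hB_U)^j\,\Pi .
\end{equation}
Moreover $\av{B_Uv}=\av{\mathcal B_N\Pi v}$. We regard $\mathcal B_N$ as an operator on functions of $s$, and we treat its terms in turn.

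\medskip\noindent{\bf Terms $j=0$ and $j\ge3$:}
The first is zero, because $U$ has only high frequencies. The sum of the others has norm $O(N^{2/3}N^{-1})=O(N^{-1/3})$ on $\ell_0$.

\medskip\noindent{\bf Term $j=1$:}
Apply it to a mode $ce^{ims}$ with $|m|\le N/4$. Only pairs of frequencies $N\kappa+ne_1$ and $-N\kappa+\tilde ne_1$ of $U$ contribute. The symbol of $G$ is evaluated at $\xi=N\kappa+(m+n)e_1+\eta$, and its gradient is $O(N^{-2})$ on the segment from $\xi$ to $N\kappa$.

Replace $\xi$ by $N\kappa$, and the coefficients of $U$ by their leading terms. The error is $O\big(N^{-2/3}(1+|m|)\,|c|\big)$. The contribution of the pair becomes
\[
\frac{-iN^{7/3}\,(\kappa\cdot c)}{N^2|\kappa|^2-\lambda}\,
\big(u_{-\kappa,\tilde n}\otimes u_{\kappa,n}+u_{\kappa,n}\otimes u_{-\kappa,\tilde n}\big)\,e^{i(m+n+\tilde n)s}.
\]
This expression changes sign when the two frequencies are exchanged, so the sum over all pairs vanishes. Hence $\mathcal B_N^{(1)}$ has norm $O(N^{-2/3})$ from $\ell_1$ to $\ell_0$.

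\medskip\noindent{\bf Term $j=2$:}
Its norm on $\ell_0$ is $O(1)$. Only triples of vectors $\kappa$ with zero sum contribute. So it shifts frequencies by at most $3n_0$, and it is also uniformly bounded on $\ell_1$.

For fixed $m$ and bounded $\lambda$, the symbol of $NG$ at $N\kappa+O(1)$ tends to the symbol of $G_0$ at $\kappa$. Each triad contains exactly one factor $\beta_a$. By \eqref{triad}, therefore,
\[
\mathcal B_N^{(2)}(ce^{ims})\to\sum_a\beta_a(s)\,\mathsf S_ac\,e^{ims}=B(s)\,ce^{ims}.
\]
On the modes $|m|\ge m_0$, both $\mathcal B^{(2)}_N$ and $B$ have norm $O(1/m_0)$ from $\ell_1$ to $\ell_0$.

\medskip
Combining the three estimates, we obtain
\begin{equation}\label{conv}
\|\mathcal B_N-B\|_{\ell_1\to\ell_0}\to0,
\end{equation}
uniformly for bounded $\lambda$ and small $\eta$.

\paragraph{Step 4. Stability:}
Let $\eta=0$ and $\re\lambda\le0$. The estimates of Step 3 give
\[
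\|G\mathcal B_N\|_{\ell_1\to\ell_1}\le C(1+|\lambda|)^{-1/2}+CN^{-1/3}.
\]
So for large $N$, the operator $I-G\mathcal B_N$ is invertible when $|\lambda|$ exceeds a fixed constant. On the remaining compact set of $\lambda$, the operator $I-GB$ is invertible on $\ell_1$ because $B$ is stable. By \eqref{conv}, so is $I-G\mathcal B_N$ for large $N$. By \eqref{red} with $z=0$, the medium $B_U$ has no eigenvalue with $\re\lambda\le0$. Thus $U$ is admissible.

\paragraph{Step 5. Convergence of the tensor:}
Let $\lambda=0$. By \eqref{red} and \eqref{conv}, the mean stress of $B_U$ satisfies
\[
\big\langle\mathcal B_N(I-G\mathcal B_N)^{-1}z\big\rangle\to\big\langle B(I-GB)^{-1}z\big\rangle ,
\]
uniformly for $\eta$ in a fixed complex ball. Both sides are holomorphic in $\eta$, so their derivatives at $\eta=0$ converge as well. By \eqref{Astar}, $A^*(B_U)\to A^*(B)$. It remains to fix $N$ large.
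\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), rotate so that $e=e_1$, and work in the space of $\varrho$-invariant tensors, with $A_0$ the given tensor. For (ii), work in $\mathcal A$, with $A_0$ in the dense set of Proposition \ref{family}(ii).

In either case, take a closed ball with centre $A_0$ and radius $r$ on which Proposition \ref{family} applies. Apply Proposition \ref{approx}, and in case (ii) rotate the flows by $Q_A$. We obtain admissible flows with Reynolds number below $\varepsilon$. Their eddy viscosity $\mathcal F(A)$ lies in the same space, is continuous in $A$, and satisfies $|\mathcal F(A)-A|\le r/2$.

Let $|A_1-A_0|\le r/2$. The map $A\mapsto A_1+A-\mathcal F(A)$ sends the ball into itself. By Brouwer's theorem it has a fixed point, at which $\mathcal F(A)=A_1$. Hence $\mathcal E$ contains a neighbourhood of $A_0$ in the space considered. This proves both assertions.
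\end{proof}

\end{document}
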